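# A cohomological resolution of singularities for arithmetic schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a scheme $X$ has a resolution of singularities, then the coherent cohomology of its blowing ups has a finitely generated direct limit. We prove this finiteness for every integral $X$ of finite type over $\mathbb Z$, over a $p$-adic ring of integers, or over a perfect field, in all dimensions. We also show that blowing ups centered in the singular locus compute the limit, and that the limit splits off the cohomology of one Macaulayfication that preserves the regular locus. It follows that the pseudo-rational locus is open and that $\mathscr O^+$ has finitely generated cohomology on smooth, proper $p$-adic rigid spaces. The results assume local uniformization for varieties over perfect fields, a consequence of the recently announced resolution in positive characteristic.

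**Contents**

1. Finiteness of cohomology as a weak form of resolution of singularities
2. Killing cohomology over regular schemes
3. Approximation by regular rings
4. Coherence in the global case

## 1. Finiteness of cohomology as a weak form of resolution of singularities

Grothendieck asked for resolutions that leave the regular points alone.

**Conjecture 1.1.** *Every integral, quasi-excellent, Noetherian scheme $X$ receives a proper, birational morphism from a regular scheme that restricts to an isomorphism over $\operatorname{Reg}(X)$.*

Outside of characteristic $0$, this is known in dimension $\le 3$ by [CP19]. Česnavičius [Čes21] proved it in all dimensions with "regular" weakened to "Cohen–Macaulay." A Macaulayfication, however, need not see the cohomology that a resolution sees. For instance, the cone over a smooth plane cubic is its own Macaulayfication, while its resolutions have $R^1\pi_*\mathscr O\neq 0$.

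Our purpose is to construct a Macaulayfication that sees all of this cohomology and preserves $\operatorname{Reg}(X)$. The cohomology in question can be defined without a resolution.

**Definition 1.2.** For an integral, Noetherian scheme $X$, the *Riemann–Zariski space* $\rho\colon \mathrm{RZ}(X)\to X$ is the inverse limit, in locally ringed spaces, of the blowing ups $\pi\colon Y\to X$ in nonzero ideals. We set
$$\mathscr C_X:=R\rho_*\mathscr O_{\mathrm{RZ}(X)}\qquad\text{and}\qquad \mathscr H^i_X:=H^i(\mathscr C_X)\cong\varinjlim\nolimits_Y R^i\pi_*\mathscr O_Y .$$

**Example 1.3.** If $\pi\colon Y\to X$ is proper and birational with $Y$ regular, then $R\pi_*\mathscr O_Y\cong\mathscr C_X$ (see Corollary 2.5). Thus Conjecture 1.1 predicts that the quasi-coherent modules $\mathscr H^i_X$ are coherent. For surfaces, such a finiteness is a main step of Lipman's proof of resolution [Lip78].

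**1.4. The base ring and the hypothesis.** Throughout, $\Lambda$ is $\mathbb Z$, a perfect field of positive characteristic, or the ring of Witt vectors of such a field. We say that $\Lambda$ *satisfies* (LU) if each of its residue fields $k$ of positive characteristic has the following property.

> Every valuation ring over $k$ of a finitely generated extension of $k$ is a filtered union of regular $k$-subalgebras of finite type.

This holds as soon as every projective $k$-variety has a proper, birational, regular model over it. No control over the smooth locus or the exceptional divisor is needed. Perry and Schreieder report in [PS26, Remark 2] that a Lean proof of resolution in arbitrary positive characteristic has been released [Ano26]. We have not examined that formalization, so we keep (LU) as an explicit hypothesis.

Here is the main result.

**Theorem 1.5** (Theorem 4.4). *Suppose that $\Lambda$ satisfies* (LU). *Let $X$ be an integral scheme of finite type over $\Lambda$, and let $U\subset\operatorname{Reg}(X)$ be a dense open.*

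(a) *The complex $\mathscr C_X$ lies in $D^b_{\mathrm{coh}}(X)$.*

(b) *We have $\mathscr H^i_X\cong\varinjlim R^i\pi_*\mathscr O_Y$, where $Y$ ranges only over the blowing ups with center disjoint from $U$.*

(c) *There is a blowing up $\pi\colon\widetilde X\to X$ with center disjoint from $U$ such that $\widetilde X$ is Cohen–Macaulay, the map $\pi$ factors through a regular scheme Zariski locally on $\widetilde X$, and the map*
$$R\pi_*\mathscr O_{\widetilde X}\to\mathscr C_X$$
*has a section in the derived category.*

**Remark 1.6.** Over a field, (a) follows from the existence of any resolution, so the content lies in (b) and (c). In mixed characteristic we use no resolution of $X$ at all. The theorem falls short of Conjecture 1.1: we do not show that $\widetilde X$ can be chosen regular, or even pseudo-rational, and we do not treat general quasi-excellent schemes.

In the three corollaries below, (LU) is assumed for the relevant $\Lambda$. The first refines the Cohen–Macaulay integral models of [Čes21, 1.8].

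**Corollary 1.7.** *Let $X$ be a connected, smooth, proper scheme over a number field $K$. There is a perfect complex $C$ of $\mathscr O_K$-modules that depends only on the function field of $X$ over $K$ and has the following properties.*

(a) *We have $C\otimes K\cong R\Gamma(X,\mathscr O)$.*

(b) *We have $C\cong R\Gamma(\mathcal X,\mathscr O)$ for every regular, proper, flat $\mathscr O_K$-model $\mathcal X$ of $X$, should one exist.*

(c) *The complex $C$ is a direct summand of $R\Gamma(\mathcal X,\mathscr O)$ for some Cohen–Macaulay, proper, flat $\mathscr O_K$-model $\mathcal X$ of $X$.*

To see this, choose any proper, flat model $\mathcal X_0$ and set $C:=R\Gamma(\mathcal X_0,\mathscr C_{\mathcal X_0})$. Then apply Example 1.3 and Theorem 1.5.

The second corollary concerns the canonical sheaves $\omega_Y$ (see §1.12) and the pseudo-rational singularities of Lipman and Teissier [LT81].

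**Corollary 1.8** (§4.5). *For $X$ as in Theorem 1.5, the submodules $\pi_*\omega_Y\subset\omega_X$, where $\pi\colon Y\to X$ ranges over the proper, birational maps from integral schemes, have a smallest member. In particular, the pseudo-rational locus of $X$ is open.*

The third is an integral version of Kiehl's finiteness theorem for the structure sheaf. It uses Theorem 1.5 (b), and it requires no algebraicity.

**Corollary 1.9** (§4.6). *Let $K$ be a complete, discretely valued field of mixed characteristic with perfect residue field. For every smooth, proper rigid space $\mathcal X$ over $K$, the analytic cohomology groups $H^i(\mathcal X,\mathscr O^+)$ are finitely generated $\mathscr O_K$-modules.*

**1.10. Previous work.** In dimension $\le3$, Theorem 1.5 (a) follows from [Lip78] and [CP19]. Chatzistamatiou and Rülling [CR15] proved that projective, birational maps between excellent, regular schemes have $R^i\pi_*\mathscr O=0$ for $i>0$. Section 2 supplies the variant with a singular source that we need. The use of Macaulayfications in place of resolutions to study rational singularities goes back to Kovács [Kov17]. MacBrough [MacB26] recently constructed normal Macaulayfications with vanishing higher direct images. Ours go in the opposite direction, since they must carry all of $\mathscr C_X$. For smooth affinoids, Bartenwerfer [Bar81] showed that the higher cohomology of $\mathscr O^+$ is killed by a nonzero constant.

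**1.11. The method.** Each class in $\mathscr H^i_X$ dies locally on some blowing up. The difficulty is to find one blowing up that works for all classes. By §2, it suffices that the blowing up factor locally through a regular scheme, which may have a much larger dimension than $X$. In §3 we construct such factorizations along valuations. For a valuation ring $V$ of mixed characteristic, we deform $V/p$ to a valuation ring of characteristic $p$, uniformize there, and lift the equations back at the cost of extra variables. In §4 a Leray filtration turns the local vanishing into global finiteness.

Several ideas are borrowed. The comparison of characteristics is modeled on Deligne's close local fields [Del84]. The lifting steps adapt the methods of Néron, Elkik [Elk73], and Popescu [Pop86]. The treatment of the regular locus uses Temkin's relative Riemann–Zariski spaces [Tem11] and parallels the reduction of local uniformization to rank one by Novacoski and Spivakovsky [NS14].

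**1.12. Notation and conventions.** A blowing up is *$U$-admissible* if its center is disjoint from $U$. Over a Noetherian scheme, such blowing ups form a cofiltered system and are stable under composition [RG71, I.5.1.4]. Every proper, birational map of integral, Noetherian schemes is dominated by a blowing up [RG71, I.5.7.12].

The *center* of a map to a local ring is the preimage of the maximal ideal. Elements of the maximal ideal $\mathfrak m$ of a regular local ring are *independent* if they are linearly independent in $\mathfrak m/\mathfrak m^2$.

For an integral $X$ of finite type over $\Lambda$, we fix a dualizing complex $\omega_X^\bullet$ that sits in degree $0$ generically. For a proper, birational $\pi\colon Y\to X$ with $Y$ integral, $\omega_Y:=H^0(\pi^!\omega_X^\bullet)$ is the lowest cohomology sheaf of $\pi^!\omega_X^\bullet$. It is torsion free.

## 2. Killing cohomology over regular schemes

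The goal of this section is Theorem 2.4, which does not use (LU). We express a cohomology class on a blowing up through its traces on torsion sheaves, and then kill these traces by flattening.

**2.1. Traces.** Fix an integral, affine, Noetherian scheme $W$, a dense open $U\subset W$, a $U$-admissible blowing up $Y\subset\mathbb P^n_W$, and a class $\alpha\in H^i(Y,\mathscr O)$ with $i>0$.

Let $S\to W$ be a $U$-admissible blowing up, and let $g\colon Y_S\to S$ be the base change of $Y$. We call a coherent $\mathscr O_{Y_S}$-module $\mathscr T$ *vertical* if it vanishes over $U$ and has Tor-dimension $\le1$ over $S$. Then $Rg_*\mathscr T$ is perfect, and $\alpha$ acts on it by an endomorphism of degree $i$. We denote the trace of this endomorphism by
$$\tau(\mathscr T)\in H^i(S,\mathscr O).$$
Since $\alpha$ acts on filtered complexes of $\mathscr O_{Y_S}$-modules compatibly with the filtration, $\tau$ is additive in short exact sequences [Ill71, V.3.7.7].

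A vertical $\mathscr T$ is the cokernel of an injection of $S$-flat modules on $\mathbb P^n_S$ that is bijective over $U$. This map stays injective after base change to any integral $S'$ whose generic point lies over $U$. Hence $\mathscr T$ is Tor-independent of $S'$. In particular, verticality and $\tau$ are compatible with further $U$-admissible blowing ups.

**Lemma 2.2.** *Let $D\subset S$ be an effective Cartier divisor disjoint from $U$. Every coherent $\mathscr O_{Y_D}$-module $\mathscr T$ that is flat over $D$ is vertical, and $\tau(\mathscr T)=0$.*

*Proof.* Verticality holds because $\mathscr O_D$ has Tor-dimension $\le 1$ over $S$. Let $\iota\colon D\hookrightarrow S$ be the inclusion. For large $m$ we have $Rg_*\mathscr T(m)=\iota_*\mathscr F$ with $\mathscr F$ a vector bundle on $D$, and $\alpha$ acts through a class in $H^i(D,\mathscr{E}nd(\mathscr F))$. Its trace is the image of this class under the map induced by
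$$\iota_*\mathscr{E}nd_D(\mathscr F)\to R\mathscr{H}om_S(\iota_*\mathscr F,\iota_*\mathscr F)\xrightarrow{\ \mathrm{tr}\ }\mathscr O_S .$$
The composite goes from a torsion sheaf to a torsion-free one, so it vanishes. Thus $\tau(\mathscr T(m))=0$ for large $m$. The Koszul complex of $\mathbb P^n$ gives
$$\sum\nolimits_{j=0}^{n+1}(-1)^j\tbinom{n+1}{j}\,\tau(\mathscr T(m+j))=0\qquad\text{for all }m,$$
and we conclude by descending induction on $m$. ∎

**Proposition 2.3.** *For every vertical $\mathscr T$, the class $\tau(\mathscr T)$ vanishes on some $U$-admissible blowing up of $S$.*

*Proof.* There are $m$ and $r$ such that every fiber $\mathscr T_s$ is a quotient of $\mathscr O(-m)^{\oplus r}$. The Hilbert polynomials of such quotients, over all fields, are well-ordered by eventual domination. Indeed, by passing to initial submodules, it suffices to consider quotients by $r$-tuples of monomial ideals. By Maclagan's theorem [Mac01], every infinite sequence of monomial ideals has an infinite subsequence that decreases weakly under inclusion. Applying this $r$ times rules out an infinite, strictly decreasing sequence of Hilbert polynomials.

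We may therefore induct on the largest Hilbert polynomial $P$ of a fiber of $\mathscr T$. If $P=0$, then $\mathscr T=0$.

Otherwise, let $D\subset S$ be the flattening stratum for $P$, which is the universal locus over which $\mathscr T$ is flat with Hilbert polynomial $P$. It is a closed subscheme because $P$ is maximal [Nit05, 5.13]. It misses $U$, and its formation commutes with base change. After blowing it up, we may assume that its ideal $\mathscr I$ is invertible. Consider
$$0\to\mathscr I\mathscr T\to\mathscr T\to\mathscr T|_D\to0. \tag{2.3.1}$$
By Lemma 2.2, the module $\mathscr T|_D$ is vertical with trace zero. So $\mathscr I\mathscr T$ is vertical and $\tau(\mathscr I\mathscr T)=\tau(\mathscr T)$. The fibers of $\mathscr I\mathscr T$ are quotients of those of $\mathscr T$, because $\mathscr I$ is invertible. It remains to show that none of them has Hilbert polynomial $P$.

This is clear away from $D$. For $s\in D$, choose a discrete valuation ring $V$ of the function field that dominates $\mathscr O_{S,s}$. Let $\varpi$ be a uniformizer, and write $\mathscr IV=(\varpi^e)$. By §2.1, the sequence (2.3.1) stays exact over $V$. If $(\mathscr I\mathscr T)_s$ had Hilbert polynomial $P$, then the surjection
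$$\varpi^e\colon\mathscr T_V/\varpi\mathscr T_V\to\varpi^e\mathscr T_V/\varpi^{e+1}\mathscr T_V$$
would be bijective. Then $\mathscr T_V/\varpi^{e+1}$ would be flat over $V/\varpi^{e+1}$, so $\operatorname{Spec}(V/\varpi^{e+1})$ would map to $D$. This contradicts $\mathscr IV=(\varpi^e)$. ∎

**Theorem 2.4.** *In the setting of §2.1, if $W$ is regular, then $\alpha$ vanishes on some $U$-admissible blowing up $S\to W$ that dominates $Y$.*

*Proof.* Since $W$ is regular, $\mathscr O_Y$ has a finite resolution $\mathscr E_\bullet$ by vector bundles on $\mathbb P^n_W$. The modules $\mathscr Q_j:=\operatorname{Coker}(\mathscr E_{j+1}\to\mathscr E_j)$ are flat over $U$. By [RG71, I.5.2.2], there is a $U$-admissible $S$ dominating $Y$ over which their strict transforms $\mathscr Q_j'$ are flat. Set
$$\mathscr T_j:=\operatorname{Ker}\big((\mathscr Q_j)_S\to\mathscr Q'_j\big).$$
The image of $(\mathscr E_{j+1})_S\to(\mathscr E_j)_S$ is torsion free, so it equals $\mathscr Q'_{j+1}$. Hence $\mathscr T_j$ is the quotient of the flat module $\operatorname{Ker}((\mathscr E_j)_S\to\mathscr Q_j')$ by the flat submodule $\mathscr Q'_{j+1}$. Moreover,
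$$\mathscr T_j=\mathscr{T}or_j^{W}(\mathscr O_Y,\mathscr O_S)\ \text{ for }j\ge1,\qquad \mathscr T_0=\operatorname{Ker}(\mathscr O_{Y_S}\to\mathscr O_\Gamma),$$
where $\Gamma\cong S$ is the graph of $S\to Y$. So every $\mathscr T_j$ is a vertical $\mathscr O_{Y_S}$-module.

Let $\mathcal Y$ be the derived fiber product of $Y$ and $S$ over $W$. The pushforward of $\mathscr O_{\mathcal Y}$ to $S$ is the pullback of the perfect complex $R\Gamma(Y,\mathscr O)$ on $W$, compatibly with the action of $\alpha$. The trace of $\alpha$ on it therefore comes from $H^i(W,\mathscr O)=0$.

On the other hand, the Postnikov filtration of $\mathscr O_{\mathcal Y}$ refines to a finite filtration by $\mathscr O_{\mathcal Y}$-modules with graded pieces $\mathscr O_\Gamma$ and the $\mathscr T_j[j]$. The class $\alpha$ acts on this filtered object, and its trace on $\mathscr O_\Gamma$ is $\alpha|_S$. By additivity,
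$$0=\alpha|_S+\sum\nolimits_j\pm\,\tau(\mathscr T_j).$$
It remains to apply Proposition 2.3 to the finitely many $\mathscr T_j$. ∎

**Corollary 2.5.** *For an integral, regular, Noetherian scheme $W$, we have $\mathscr C_W\cong\mathscr O_W$.*

*Proof.* Theorem 2.4 treats the positive degrees, and normality treats degree $0$. ∎

## 3. Approximation by regular rings

To apply Theorem 2.4 to a singular scheme, we need many regular schemes that map to it. They are supplied by Theorem 3.5 and Proposition 3.6. In this section we assume that $\Lambda$ satisfies (LU).

**Definition 3.1.** A local $\Lambda$-algebra $R$ is *ind-regular* if every map to $R$ from a $\Lambda$-algebra of finite type factors through a regular $\Lambda$-algebra of finite type.

Regular loci are open, so it is equivalent to ask for a factorization through a local map from a regular local ring essentially of finite type over $\Lambda$.

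**3.2. Obstructions to deformations.** We will use three facts.

(1) For an extension $V\subset V'$ of valuation rings, $H^{-j}(L_{V'/V})$ vanishes for $j>1$ and is torsion free for $j=1$ [GR03, 6.5.8]. If the fraction fields have characteristic $0$, it follows that $L_{V'/V}\cong\Omega_{V'/V}[0]$. Like every module over a valuation ring, this has Tor-amplitude in $[-1,0]$.

(2) Let $A'\to A$ be a surjection with square-zero kernel $I$, let $B$ be an $A$-algebra, let $M$ be a $B$-module, and let $I\to M$ be $A$-linear. There is an obstruction in $\operatorname{Ext}^2_B(L_{B/A},M)$ to finding an $A'$-algebra that is a square-zero extension of $B$ by $M$ and induces the given map $I\to M$. Such an algebra exists when the obstruction vanishes [SP, 08SP].

(3) Every module has a pure-injective ultrapower [JL89, Ch. 7]. If $M$ is pure-injective and $L$ has Tor-amplitude in $[-1,0]$, then $\operatorname{Ext}^2(L,M)=0$. Indeed, $M$ is a direct summand of some $N^\vee:=\operatorname{Hom}_{\mathbb Z}(N,\mathbb Q/\mathbb Z)$, and $\operatorname{Ext}^2(L,N^\vee)\cong H^{-2}(L\otimes^LN)^\vee$.

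In the next two lemmas, $V$ is a valuation ring over $\Lambda$ in which a prime number $p$ is a nonzero nonunit. We localize $\Lambda$ at $p$ and set $k:=\Lambda/p$.

**Lemma 3.3.** *Let $(S,\mathfrak m)$ be a local ring of a smooth $\Lambda$-algebra with $p\in\mathfrak m$. Let $F\in S$ satisfy $F\equiv p \bmod\mathfrak m^2$, set $D:=S/F$, and let $t\in\overline S:=S/p$ be the image of $F$. For every local $\Lambda$-map $D\to V$, there are an elementary extension $V^*$ of $V$ and a valuation ring $V^\flat$ over $\overline S$ such that*
$$V^\flat/t\cong V^*/p\qquad\text{as algebras over}\quad\overline S/t=D/p .$$

*Proof.* The ring $D$ is a regular domain in which $p\ne0$. So $t$ is a nonzerodivisor of $\overline S$, and $t\in\mathfrak m^2\overline S$.

*Claim 3.3.1. The complex $L_{V/D}$ has Tor-amplitude in $[-1,0]$.*

Write $V=Q/J$ with $Q$ a polynomial ring over $S$ in some set of variables. By §3.2 (1), we have $L_{V/Q}\cong (J/J^2)[1]$ and $J/J^2\subset\Omega_{Q/\Lambda}\otimes V$. In particular, $J/J^2$ is torsion free.

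Let $\mathfrak n\subset Q$ be the center of $V$. Since $Q$ is a filtered union of essentially smooth $\Lambda$-algebras, $p\notin\mathfrak n^2$. Hence $F\notin\mathfrak n^2$, and the class of $F$ does not lie in $\mathfrak m_V\cdot J/J^2$. As $V$ is a valuation ring, the quotient of $J/J^2$ by this class is torsion free, so flat. Thus $L_{V/(Q/F)}$ is a flat module in degree $-1$. The claim follows because $Q/F$ is a polynomial ring over $D$.

By an *$n$-lift* of $V$ we mean an $\overline S/t^n$-algebra $B$ that is flat over $k[t]/t^n$, together with a $D/p$-isomorphism $B/t\cong V/p$. For example, $V/p$ is a $1$-lift.

*Claim 3.3.2. If $B$ is an $n$-lift of $V$, then some elementary extension $V'$ of $V$ has an $(n+1)$-lift $E$ with an $\overline S$-map $B\to E/t^n$ that lifts $V/p\to V'/p$.*

Set $(V^0,B^0):=(V,B)$. Inductively, let $(V^{j+1},B^{j+1})$ be an ultrapower of $(V^j,B^j)$ for which $M^{j+1}:=V^{j+1}/p$ is pure-injective as a $V^j/p$-module. Each $B^j$ is an $n$-lift of $V^j$. Flatness over $k[t]/t^n$ and over $\Lambda$ makes the relevant base changes Tor-independent, so
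$$L_{B^0/(\overline S/t^n)}\otimes^L V/p\cong L_{V/D}\otimes^LV/p,$$
$$L_{B^{j+1}/B^j}\otimes^LV^{j+1}/p\cong L_{V^{j+1}/V^j}\otimes^LV^{j+1}/p .$$
By Claim 3.3.1 and §3.2 (1), these complexes have Tor-amplitude in $[-1,0]$.

By §3.2 (2) and (3), there is an $\overline S/t^{n+1}$-algebra $E^0$ that is a square-zero extension of $B^0$ by $M^1$, in which $t^n$ equals $1\in M^1$. In the same way, we inductively find an $E^j$-algebra $E^{j+1}$ that is a square-zero extension of $B^{j+1}$ by $M^{j+2}$ and induces the inclusion $M^{j+1}\to M^{j+2}$.

Set $V':=\bigcup_jV^j$ and $E:=\varinjlim E^j$. Then $E$ is an extension of $\varinjlim B^j$ by $\varinjlim M^j=V'/p$, and this ideal is freely generated over $V'/p$ by $t^n$. So $E/t\cong V'/p$, and multiplication by $t^n$ identifies $E/t$ with $t^nE$. This means that $E$ is flat over $k[t]/t^{n+1}$, which proves the claim.

By iterating Claim 3.3.2, we get an elementary chain $V=V_1\subset V_2\subset\cdots$ with $m$-lifts $B_m$ of $V_m$ and maps $B_m\to B_{m+1}/t^m$. Set
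$$V^*:=\bigcup\nolimits_mV_m\qquad\text{and}\qquad V^\flat:=\varprojlim\nolimits_n\ \varinjlim\nolimits_{m\ge n}B_m/t^n .$$
The ring $V^\flat$ is $t$-adically complete and $t$-torsion free, with $V^\flat/t\cong V^*/p$. In particular, it is local, and the ideals of $V^\flat/t$ are totally ordered.

It remains to see that $V^\flat$ is a valuation ring. We have $\mathfrak mV^\flat=(a,t)$ for some $a$, and $t\in(a,t)^2$. It follows that $t\in(a^2)$, so $t=ab$ with $a$ and $b$ nonunits.

We claim that every $x\notin(t)$ divides $t$. If $a\in(x,ab)$, then $x$ divides $a$, because $b$ is a nonunit. Otherwise $x\in(a,ab)$, so $x=ax'$. In this case $x'\notin(b)=(b,ab)$, so $b\in(x',ab)$. Thus $x'$ divides $b$, and the claim follows.

Every nonzero element of $V^\flat$ has the form $t^nx$ with $x\notin(t)$. It divides $t^{n+1}$, so $V^\flat$ is a domain. The ideals $(x)=(x,t)$ are totally ordered, and $(t^{n+1})\subset(t^nx)\subset(t^n)$. So all the principal ideals are totally ordered. ∎

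**Lemma 3.4.** *Let $D\to V$ be a local map from a regular local ring essentially of finite type over $\Lambda$, and let $h\in D$ map into $pV$. There is a factorization $D\to D'\to V$, with $D'\to V$ of the same kind, such that $h\in pD'$.*

*Proof.* Suppose first that $\mathfrak m_V=pV$. Then $D$ has a regular system of parameters $p,f_1,\dots,f_r$. Let $D'$ be the localization of $D[y_1,\dots,y_r]/(f_j-py_j)$ at the center of $V$. The elements $f_j-py_j$ are independent there, so $D'$ is regular. Moreover, $\mathfrak m_DD'=pD'$.

Otherwise $p=ab$ with $a,b\in\mathfrak m_V$. If $p\notin\mathfrak m_D^2$, we replace $D$ by the localization of $D[a,b]/(p-ab)$ at the center, which is regular. So we may assume that $p\in\mathfrak m_D^2$.

Present $D$ as the quotient of a local ring of a polynomial $\Lambda$-algebra by independent elements. In the cotangent space of that local ring, $p$ is nonzero and lies in the span of these elements. After changing them, we may assume that one of them, $F$, is congruent to $p$ modulo the square of the maximal ideal. Let $S$ be the quotient by the others. Then $S/p$ is regular and $k$ is perfect, so $S$ is essentially smooth over $\Lambda$. Thus Lemma 3.3 applies to $D=S/F$.

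Lift $h$ to $S$. Its image in $V^\flat$ is divisible by $t$. By (LU), the valuation ring $V^\flat$ is ind-regular over $k$. So $\overline S\to V^\flat$ factors through a local map $C\to V^\flat$, where $C$ is regular, local, essentially of finite type over $k$, and $h\in tC$. Write
$$C=\overline S[x]_{\mathfrak n}/(f_1,\dots,f_r)$$
for finitely many variables $x$ and polynomials $f_j\in S[x]$ that are independent in $\overline S[x]_{\mathfrak n}$.

Lift the images of the $x$ in $V^\flat/t\cong V^*/p$ to $V^*$. Then $f_j(x)=py_j$ for some $y_j\in V^*$. Let $T$ be the localization of $S[x,y]$ at the center of $V^*$. The quotient $T/(p,f_j-py_j)$ is a localization of $C[y]$, so $p$ and the $f_j-py_j$ are independent in $T$. Since $F\equiv p\bmod\mathfrak m_T^2$, so are $F$ and the $f_j-py_j$. Therefore
$$D'':=T/(F,\ f_1-py_1,\dots,f_r-py_r)$$
is a regular $D$-algebra that maps to $V^*$. As $D''/p$ is a localization of $(C/t)[y]$, we have $h\in pD''$.

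Spread $D''$ out to a regular $D$-algebra of finite type in which $p$ divides $h$. The existence of a $D$-map from this algebra to $V^*$ is an existential statement with parameters in $V$. So there is also a $D$-map to $V$, and we let $D'$ be the localization at its center. ∎

**Theorem 3.5.** *Every valuation ring $V$ over $\Lambda$ is ind-regular.*

*Proof.* If $V$ contains a field, this follows from (LU) or from local uniformization in characteristic $0$ [Zar40]. So suppose that a prime $p$ is a nonzero nonunit of $V$. Localize $\Lambda$ at $p$, and let $A=\Lambda[x_1,\dots,x_n]/I$ be a subalgebra of $V$.

Apply [Zar40] to $V[1/p]$, and scale the new generators by powers of $p$. In this way we enlarge $A$ so that $A[1/p]$ is smooth over $\Lambda[1/p]$ at the center of $V[1/p]$. After reordering the variables, there are $f=(f_1,\dots,f_r)$ in $I$, a polynomial $g$, and an integer $c\ge0$ such that:

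- $gI\subset(f)$, and $g$ has a nonzero image in $V$;
- the determinant $\Delta$ of $(\partial f_i/\partial x_j)_{i,j\le r}$ satisfies $\Delta w=p^c$ for some $w\in V$.

Start from the localization of $\Lambda[x,w]$ at the center of $V$, and apply Lemma 3.4 repeatedly. If $ph$ maps to zero in $V$, then so does $h$. We therefore reach a regular local $D\to V$ in which the $f_j$ and $\Delta w-p^c$ are divisible by $p^{2c+2}$.

Let $\xi\in D^n$ be the image of $x$, and let $J$ be the above Jacobian matrix at $\xi$. Then $\det J$ divides $p^c$ in $D$, so $p^cJ^{-1}$ has entries in $D$. For variables $z=(z_1,\dots,z_r)$, Taylor's formula shows that
$$G(z):=p^{-c-1}J^{-1}f\big(\xi+p^{c+1}(z,0)\big)$$
lies in $D[z]^r$ and is congruent to $z$ modulo $p$. Moreover, $G(0)$ maps to zero in $V$, since $f(\xi)$ does.

Let $B$ be the localization of $D[z]/(G)$ at the center of the map to $V$ given by $z\mapsto0$. It is essentially étale over $D$, so it is a regular domain. The point $\xi':=\xi+p^{c+1}(z,0)\in B^n$ lifts the given point of $V^n$. It satisfies $f(\xi')=0$ and $g(\xi')\ne0$. Hence $I$ vanishes at $\xi'$, and we get the desired $A\to B\to V$. ∎

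The next result allows us to leave the regular locus untouched.

**Proposition 3.6.** *Let $P$ be a regular local ring essentially of finite type over $\Lambda$. Let $V$ be a valuation ring over $\Lambda$ whose fraction field is $P/\mathfrak m_P$. Then the preimage $R\subset P$ of $V$ is ind-regular.*

*Proof.* We may assume that $V$ is not a field. Choose a $\varpi\in\mathfrak m_R\setminus\mathfrak m_P$. Let $A\subset R$ be of finite type over $\Lambda$. Since $P$ is a localization of $R$, we may enlarge $A$ so that it contains $\varpi$ and has $P$ as a localization.

Write $A=S/I$ with $S$ a polynomial $\Lambda$-algebra, lift $\varpi$ to $S$, and let $\mathfrak p\subset S$ be the center of $P$. There are $f=(f_1,\dots,f_r)$ in $I$, independent in $S_{\mathfrak p}$, and a $g\in S\setminus\mathfrak p$ such that $gI\subset(f)$.

By Theorem 3.5, the map $A\to V$ factors through a local map from a regular ring
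$$T/(h_1,\dots,h_s),\qquad T=S[y]_{\mathfrak n},$$
where the $h_j$ are independent in $T$. In particular, $f=ch$ for an $r\times s$ matrix $c$ over $T$. By lifting the images of the $y$ from $V$ to $R$, we get a local $S$-map $T\to R$ that sends the $h_j$ into $\mathfrak m_P$.

Let $\mathfrak q:=\operatorname{Ker}(T\to V)$. The ring $T_{\mathfrak q}$ is a localization of $S_{\mathfrak p}[y]$ at a prime above $\mathfrak p$, so the $f_j$ are independent in it. Since the $h_j$ lie in $\mathfrak q$, the matrix $c$ has rank $r$ modulo $\mathfrak q$. After reordering, $c=(c_0\,|\,c_1)$ with $c_0$ square and $\Delta:=\det c_0\notin\mathfrak q$. For a column $w$ of $s-r$ new variables, set
$$E(w):=\begin{pmatrix}-\operatorname{adj}(c_0)\,c_1w\\ \Delta w\end{pmatrix},\qquad\text{so that}\qquad cE(w)=0 .$$
Define
$$B:=T[w]_{(\mathfrak n,w)}\big/\big(h-\varpi E(w)\big).$$
The entries of $\varpi E(w)$ lie in $(\mathfrak n,w)^2$, so $B$ is regular.

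In $P$, the elements $\varpi$ and $\Delta$ are units and $ch=0$. Hence $w_j\mapsto h_{r+j}/(\varpi\Delta)$ solves $h=\varpi E(w)$ in $P$. These values lie in $\mathfrak m_P\subset\mathfrak m_R$, so we obtain a $T$-map $B\to R$.

In $B$ we have $f=ch=\varpi cE(w)=0$. Moreover, $B$ is a domain, and $g\neq0$ in $B$ because $g\ne0$ in $R$. So $IB=0$, and $A\to R$ factors through $B$. ∎

## 4. Coherence in the global case

We now combine §§2–3 by a compactness argument. We keep the assumptions of Theorem 1.5. For a Noetherian domain $A$, we abbreviate $H^i(\mathrm{RZ}(\operatorname{Spec}A),\mathscr O)$ to $\mathscr H^i(A)$.

**Lemma 4.1.** *Let $A\subset A'$ be Noetherian domains such that the inclusion factors through a regular domain $B$. The map $\mathscr H^i(A)\to\mathscr H^i(A')$ vanishes for $i>0$ and has image in $A'$ for $i=0$.*

*Proof.* Represent a class on $\mathrm{Bl}_I(A)$ with $I\ne0$, and pull it back to $\mathrm{Bl}_{IB}(B)$. For $i=0$, the pullback lies in $B$ by normality. For $i>0$, Theorem 2.4 shows that it vanishes on some $\mathrm{Bl}_{I'}(B)$ that dominates $\mathrm{Bl}_{IB}(B)$, where $I'$ contains a power of $I$. Then $I'A'\ne0$, and the class vanishes on $\mathrm{Bl}_{I'A'}(A')$. ∎

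**4.2. The relative Riemann–Zariski space.** Let $\mathrm{RZ}_U(X)$ be the inverse limit of the $U$-admissible blowing ups of $X$. It is quasi-compact and surjects onto each of them. Its local ring $R$ at a point is the filtered union of the coordinate rings $A$ of the affine neighborhoods of the images of that point. We recall the structure of $R$ (compare with [Tem11]).

An ideal that cuts out $X\setminus U$ becomes principal in $R$. Let $\varpi$ be a generator. Every finitely generated ideal of $R$ that contains a power of $\varpi$ comes from the center of a further $U$-admissible blowing up, so it is principal. Since $R$ is local, every element outside of $\mathfrak p:=\bigcap_n\varpi^nR$ then divides a power of $\varpi$, and of any two such elements one divides the other.

If $\varpi$ is a unit, then $R$ is a local ring of $U$. Otherwise $P:=R[1/\varpi]$ is local with maximal ideal $\mathfrak p$, and $R/\mathfrak p$ is a valuation ring of $P/\mathfrak p$. The ring $P$ is a filtered union of coordinate rings of opens of $U$, so it is a local ring of $U$. In both cases, Proposition 3.6 shows that $R$ is ind-regular. Consequently:

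$(*)$ *Every $A$ as above is contained in another such ring $A'$ for which $A\to A'$ factors through a regular domain.*

**Proposition 4.3.** *There is a $U$-admissible blowing up $g\colon X'\to X$ that factors through a regular scheme Zariski locally on $X'$, and for which the map*
$$g^{-1}\mathscr H^i_X\to\mathscr H^i_{X'}$$
*vanishes for $i>0$ and has image in $\mathscr O_{X'}$ for $i=0$.*

*Proof.* Apply $(*)$ at each point of $\mathrm{RZ}_U(X)$, with $\operatorname{Spec}A$ an affine open of $X$. By quasi-compactness, the preimages of finitely many of the resulting $\operatorname{Spec}A'$ cover $\mathrm{RZ}_U(X)$. Let $X'$ dominate the blowing ups on which these opens lie. Their preimages cover $X'$, and Lemma 4.1 gives the assertion on stalks. ∎

**Theorem 4.4.** *The assertions* (a), (b), *and* (c) *of Theorem 1.5 hold.*

*Proof.* (a) We may assume that $X$ is affine. The modules $\mathscr H^n_X$ are quasi-coherent and vanish for $n>\dim X$. So we need to show that $H:=H^n(\mathrm{RZ}(X),\mathscr O)$ is finitely generated for each $n$.

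By iterating Proposition 4.3, we get a tower of $U$-admissible blowing ups
$$X=X_0\leftarrow X_1\leftarrow\dots\leftarrow X_{n+1}.$$
They all have the same Riemann–Zariski space, so there are compatible Leray spectral sequences
$$E_2^{ab}=H^a(X_j,\mathscr H^b_{X_j})\Rightarrow H^{a+b}(\mathrm{RZ}(X),\mathscr O).$$
Let $H=F^0_j\supset\dots\supset F^n_j$ be the filtration given by $X_j$.

The map from the $j$-th spectral sequence to the next vanishes on $E_2^{ab}$ for $b>0$, and it is the identity on $H$. Therefore $F^a_j\subset F^{a+1}_{j+1}$ for $a<n$. It follows that $H=F^n_n$, which is the image of $H^n(X_n,\mathscr H^0_{X_n})$. On $X_{n+1}$, the sheaf $\mathscr H^0_{X_n}$ maps into the structure sheaf. Hence
$$H^n(X_{n+1},\mathscr O)\to H$$
is surjective. Its source is finitely generated because $X_{n+1}\to X$ is proper.

(b) Let $\sigma\colon\mathrm{RZ}(X)\to\mathrm{RZ}_U(X)$ be the natural map. In the notation of §4.2, the stalk of $R^i\sigma_*\mathscr O$ at a point is $\varinjlim_A\mathscr H^i(A)$. By $(*)$ and Lemma 4.1, this is zero for $i>0$ and is $R$ for $i=0$. So $R\sigma_*\mathscr O=\mathscr O$. Since cohomology commutes with the inverse limit that defines $\mathrm{RZ}_U(X)$, the claim follows.

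(c) By (b), the complex $\mathscr C_X$ is the filtered colimit of the complexes $R\pi_*\mathscr O_Y$ for $U$-admissible $Y$, and these lie in degrees $\ge0$. For every $\mathscr K\in D^b_{\mathrm{coh}}(X)$, we therefore have
$$\varinjlim\nolimits_Y\operatorname{Hom}(\mathscr K,R\pi_*\mathscr O_Y)\cong\operatorname{Hom}(\mathscr K,\mathscr C_X). \tag{4.4.1}$$
By (a), we may take $\mathscr K=\mathscr C_X$. The identity then lifts to a section of $R\pi_*\mathscr O_Y\to\mathscr C_X$ for some $Y$, and hence for every blowing up that dominates $Y$. We may assume that $Y$ dominates the $X'$ of Proposition 4.3.

By [Čes21, 5.2], an integral, excellent, Noetherian scheme has a Cohen–Macaulay blowing up whose center misses its Cohen–Macaulay locus. Applying this to $Y$ gives $\widetilde X$. ∎

We finish by deducing the two remaining corollaries.

**4.5. Proof of Corollary 1.8.** It suffices to consider blowing ups, and (4.4.1) holds equally for the system of all of them. Set
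$$\mathbb D(-):=H^0\big(R\mathscr{H}om(-,\omega_X^\bullet)\big).$$
By duality, $\mathbb D(R\pi_*\mathscr O_Y)=\pi_*\omega_Y$. These modules are torsion free, so they form a decreasing system of submodules of $\omega_X$. Each of them contains the image $\mathscr J$ of $\mathbb D(\mathscr C_X)\to\omega_X$.

Let $s\colon\mathscr C_X\to R\pi_*\mathscr O_Y$ be a section as in (c). The composite $\mathscr O_X\to\mathscr C_X\xrightarrow{s}R\pi_*\mathscr O_Y$ and the unit map agree after mapping to $\mathscr C_X$. By (4.4.1), they agree after enlarging $Y$. For this $Y$, the inclusion $\pi_*\omega_Y\subset\omega_X$ factors through $\mathbb D(\mathscr C_X)$. So $\pi_*\omega_Y=\mathscr J$ is the smallest member.

By [LT81, §2] and local duality, $\mathscr O_{X,x}$ is pseudo-rational exactly when it is normal and Cohen–Macaulay and the trace on canonical modules is surjective for all its proper, birational models. Every blowing up of $\mathscr O_{X,x}$ extends to $X$, so the last condition says that $\mathscr J_x=\omega_{X,x}$. All three conditions are open. ∎

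**4.6. Proof of Corollary 1.9.** The ring $\mathscr O_K$ is finite over the Witt vectors $\Lambda$ of its residue field. Choose a proper, flat formal model $\mathfrak X$ of $\mathcal X$ (see [Lüt90]), and let $\mathrm{sp}\colon\mathcal X\to\mathfrak X$ be the specialization map. By the finiteness theorem for proper formal schemes, it suffices to show that the $\mathscr O_{\mathfrak X}$-modules $R^i\mathrm{sp}_*\mathscr O^+$ are coherent.

This is a local question. By [Elk73, Théorème 7], we may assume that $\mathfrak X=\operatorname{Spf}\widehat A$, where $A$ is flat and of finite type over $\mathscr O_K$ and $U:=\operatorname{Spec}A[1/p]$ is smooth. The ringed space $(\mathcal X,\mathscr O^+)$ is the inverse limit of the admissible formal blowing ups of $\mathfrak X$ [Sch12, 2.22]. These are the $p$-adic completions of the $U$-admissible blowing ups $Y$ of $\operatorname{Spec}A$. By the theorem on formal functions,
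$$H^i(\mathcal X,\mathscr O^+)\cong\big(\varinjlim\nolimits_YH^i(Y,\mathscr O)\big)\otimes_A\widehat A,$$
compatibly with localization on $\mathfrak X$.

The irreducible components of $\operatorname{Spec}A$ are disjoint over $U$, so some $U$-admissible blowing up $Y_0$ separates them. Apply Theorem 1.5 (a) and (b) to the components of $Y_0$. Since $Y_0$ is proper over $A$, the direct limit above is a finite $A$-module. The coherence follows. ∎

## References

[Ano26] Anonymous, Lean project containing a proof of resolution of singularities in positive characteristic (2026), as reported in [PS26, Remark 2].

[Bar81] W. Bartenwerfer, *Die höheren metrischen Kohomologiegruppen affinoider Räume*, Indag. Math. 43 (1981).

[Čes21] K. Česnavičius, *Macaulayfication of Noetherian schemes*, Duke Math. J. 170 (2021).

[CP19] V. Cossart and O. Piltant, *Resolution of singularities of arithmetical threefolds*, J. Algebra 529 (2019).

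[CR15] A. Chatzistamatiou and K. Rülling, *Vanishing of the higher direct images of the structure sheaf*, Compos. Math. 151 (2015).

[Del84] P. Deligne, *Les corps locaux de caractéristique $p$, limites de corps locaux de caractéristique $0$*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[Elk73] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. École Norm. Sup. 6 (1973).

[GR03] O. Gabber and L. Ramero, *Almost ring theory*, Lecture Notes in Math. 1800, Springer, 2003.

[Ill71] L. Illusie, *Complexe cotangent et déformations I*, Lecture Notes in Math. 239, Springer, 1971.

[JL89] C. U. Jensen and H. Lenzing, *Model theoretic algebra*, Gordon and Breach, 1989.

[Kov17] S. Kovács, *Rational singularities*, arXiv:1703.02269.

[Lip78] J. Lipman, *Desingularization of two-dimensional schemes*, Ann. of Math. 107 (1978).

[LT81] J. Lipman and B. Teissier, *Pseudo-rational local rings and a theorem of Briançon–Skoda about integral closures of ideals*, Michigan Math. J. 28 (1981).

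[Lüt90] W. Lütkebohmert, *Formal-algebraic and rigid-analytic geometry*, Math. Ann. 286 (1990).

[Mac01] D. Maclagan, *Antichains of monomial ideals are finite*, Proc. Amer. Math. Soc. 129 (2001).

[MacB26] E. MacBrough, *Normal Macaulayfication*, arXiv:2611.35647.

[Nit05] N. Nitsure, *Construction of Hilbert and Quot schemes*, in Fundamental algebraic geometry, Amer. Math. Soc., 2005.

[NS14] J. Novacoski and M. Spivakovsky, *Reduction of local uniformization to the rank one case*, arXiv:1204.4751.

[Pop86] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986).

[PS26] A. Perry and S. Schreieder, *Resolution of singularities in large characteristic*, in Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

[RG71] M. Raynaud and L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).

[Sch12] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).

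[SP] The Stacks Project Authors, *The Stacks Project*.

[Tem11] M. Temkin, *Relative Riemann–Zariski spaces*, Israel J. Math. 185 (2011).

[Zar40] O. Zariski, *Local uniformization on algebraic varieties*, Ann. of Math. 41 (1940).
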